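\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Higher secant varieties of almost all minimal orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

Let $V$ be an irreducible module for a simple complex algebraic group, and
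let $C\subseteq V$ be the cone of highest weight vectors. We prove that,
with finitely many exceptions in total, all higher secant varieties of
$\PP C$ have the expected dimension, unless $V$ belongs to one of a few
series of matrix spaces for the classical groups. These series, which
include the adjoint modules, are defective. The theorem extends that of
Alexander and Hirschowitz, up to a finite list, from symmetric powers to
all irreducible modules of all simple groups. For semisimple groups we
prove a similar statement when $\dim V\geq 18(\dim C)^3$.

The main tool is a local criterion that applies to any invariant cone in
an irreducible module. It settles all but eleven series of modules, each
consisting of tensors of order three. These need a second argument.

\section{Introduction and results}

An irreducible module $V=V_\lambda$ of a semisimple complex algebraic group
$G$ contains a distinguished cone, the orbit $C$ of a highest weight
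vector. Its image $X=\PP C$ is the \emph{minimal orbit} in $\PP V$. We take
$G$ simply connected and $\lambda$ non-zero on each simple factor, and put
\[ n:=\dim C,\qquad N:=\dim V,\qquad
   kC:=\{v_1+\dots+v_k\mid v_1,\dots,v_k\in C\}. \]
The closure $\overline{kC}$ is the cone over a secant variety of $X$, and
has dimension at most $\min\{kn,N\}$. We call $C$ \emph{defective} if its
dimension is smaller than this for some $k$.

Baur and Draisma \cite{BD04} described $\overline{kC}$ for the adjoint
modules of the classical groups, where large defects occur. They proposed
to determine the secant varieties of the minimal orbit in every irreducible
module. For simple groups we solve the dimension part of this problem, up
to finitely many cases.

Complete answers have so far been found one family at a time. The model is
the theorem of Alexander and Hirschowitz on symmetric powers \cite{AH95}.
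Other solved families are the point-line flags in the plane and some small
products \cite{BD10}, the Segre--Veronese varieties with all degrees at
least three \cite{ABGO24}, and the weight $\omega_1+\omega_2$ of $\SL_m$
\cite{BCI26}. Sufficiently high multiples of a fixed weight are covered by
\cite{AH00}. Baur, Draisma and de Graaf \cite{BDG07} made extensive
computations, and conjectured that only finitely many Grassmannians other
than those of lines are defective; for partial results on spinor varieties
and Lagrangian Grassmannians see \cite{FMR}. The strongest general result
we know is due to Taveira Blomenhofer and Casarotti \cite{BC23}: for any
irreducible invariant cone in an irreducible module, $\overline{kC}$ has
the expected dimension if $|k-N/n|\geq n$. This leaves open the values of
$k$ near $N/n$, which decide the generic rank.

Suppose that $G$ is classical, with standard module $E$ of dimension $m$;
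we write $\SO_m$ also for the spin group. Give the fundamental weight
$\omega_h$ the \emph{size} $\min\{h,m-h\}$ if $G=\SL_m$, and $h$ otherwise,
and extend additively. We call the dominant weights of size $1$, $2$ and
$3$ \emph{linear}, \emph{quadratic} and \emph{cubic}. For large $m$ and up
to duality, the quadratic weights are
\[ 2\omega_1,\ \omega_2\quad(\SL_m,\ \SO_m,\ \Sp_m)
   \qquad\text{and}\qquad \omega_1+\omega_{m-1}\quad(\SL_m). \]
Three of these seven series are the adjoint modules of \cite{BD04}. The
others are spaces of symmetric or skew-symmetric matrices.

\begin{thm}\label{thm:simple}
There is a finite list of pairs $(G,\lambda)$ such that for every pair with
$G$ simple that is not on the list, $C$ is defective if and only if $G$ is
classical and $\lambda$ is quadratic.
\end{thm}

The list is finite for all types and ranks together. Thus only finitely
many spinor varieties and Lagrangian Grassmannians are defective, and the
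exceptional groups have only finitely many defective modules. We do not
determine the list.

\begin{cor}\label{cor:rank}
For $G$ simple, outside the finite list and the quadratic series, a general
element of $V$ is a sum of $\lceil N/n\rceil$ and no fewer elements of $C$.
If $(k+1)n\leq N$, then a general element of $kC$ is a sum of $k$ elements
of $C$ in only one way, up to order.
\end{cor}

The second statement follows from Theorem \ref{thm:simple} and
\cite[Theorem 1.5]{MM22}. That result gives uniqueness for any
non-degenerate variety with non-degenerate Gauss map for which
$\dim\overline{(k+1)C}=(k+1)n\leq N$, and a smooth non-linear variety has
non-degenerate Gauss map.

Most of Theorem \ref{thm:simple} comes from a local criterion. Let $Y$ be a
germ of a submanifold at a smooth point $p$ of a variety $X\subseteq\PP V$.
Let $I_Y\subseteq\fm$ be the ideals of $Y$ and $p$ in the analytic local
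ring $\mathcal O_{X,p}$. We call $Y$ \emph{free} if, after trivialising
$\mathcal O(1)$, the map
\[ V^*\longrightarrow \mathcal O_{X,p}/(\fm^4+\fm^2I_Y+I_Y^2) \]
is surjective.

\begin{thm}\label{thm:criterion}
Let $V$ be an irreducible module of dimension $N$ for a connected reductive
group $G$, and let $C\subseteq V$ be any irreducible $G$-stable cone of
dimension $n$. If $\PP C$ contains a free surface germ and $N\geq 18n^3$,
then $C$ is not defective.
\end{thm}

For example, Theorem \ref{thm:criterion} and Lemma \ref{lm:grass} below
show that the spinor variety of $\SO_{2r}$ is not defective for $r\geq33$.
They also give a result for groups that are not simple.

\begin{thm}\label{thm:semisimple}
With finitely many exceptions, the following holds for $G$ semisimple. If
$N\geq18n^3$ and $C$ is defective, then $G=\SL_2\times G'$ and
$\lambda=d\omega+\lambda'$, where $\omega$ is the fundamental weight of
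$\SL_2$, $d\geq3$, and $\lambda'$ is a sum of one or two fundamental
weights of $G'$.
\end{thm}

Such products can indeed be defective. For $\PP^1\times\PP^a\times\PP^a$ in
multidegree $(2e,1,1)$, $a\geq 1$, the elements of $V$ are block Hankel
matrices of size $(e+1)(a+1)$. Those in $C$ have rank one, a general one is
invertible, and $N/n=(e+\frac12)(a+1)$.

The idea behind Theorem \ref{thm:criterion} is as follows. When three
tangent spaces collide along a free surface, one vector in the limit can be
varied while a complement to it stays fixed. Many such triples provide
enough independently varying vectors to close the gap left in \cite{BC23}.
Section \ref{sec:sums} prepares the linear algebra, and Section
\ref{sec:large} carries out this plan. For the cubic weights, $N/n^3$ tends
to a constant that is too small for the criterion. They are the subject of
Section \ref{sec:cubic}.

\section{Ingredients: sums of general subspaces}\label{sec:sums}

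By Terracini's lemma, $\dim\overline{kC}$ is the dimension of the sum of
the tangent spaces to $C$ at $k$ general points. By semicontinuity we get a
lower bound if we specialise the points, or replace a group of tangent
spaces by a limit of their sum. To prove that $C$ is not defective, it
suffices to treat $k=\lfloor N/n\rfloor$ and $k=\lceil N/n\rceil$.

We need two facts about general translates of subspaces. The first is a
standard consequence of Schur's lemma.

\begin{lm}\label{lm:average}
Let $V$ be an irreducible module for a connected reductive group $G$, and
let $D,U\subseteq V$ be subspaces. For general $g\in G$ we have
$\dim(gD\cap U)\leq\dim D\cdot\dim U/\dim V$.
\end{lm}

\begin{proof}
Choose a Hermitian form invariant under a maximal compact subgroup, and
write $\Pi_D$ for the orthogonal projection onto $D$. The average of
$\Pi_{gD}$ over that subgroup is the scalar $\dim D/\dim V$, and
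$\dim(gD\cap U)\leq\tr(\Pi_{gD}\Pi_U)$. So the inequality holds for some
$g$, and hence for general $g$.
\end{proof}

For the second fact, let a connected group $G$ act linearly on $V$. Fix a
subspace $F$ and finitely many subspaces $D_\tau$, called \emph{types}. A
\emph{general sum} is a space
\[ R=F+g_1D_{\tau(1)}+\dots+g_lD_{\tau(l)} \]
with $(g_1,\dots,g_l)$ general; the translates are its \emph{members}. Its
\emph{nominal dimension} is the sum of the dimensions of $F$ and of the
members, and its \emph{loss} is the nominal dimension minus $\dim R$. A
\emph{round} adds one new general member of each type. Put
\[ \delta_\tau(R):=\dim(gD_\tau\cap R)\quad(g\text{ general}),\qquad
   \delta(R):=\sum_\tau\delta_\tau(R). \]
These numbers do not decrease when members are added, and a positive loss
implies $\delta(R)>0$. The next lemma is a relative form of the
stationarity lemma of \cite{BC23}, which goes back to \AA dlandsvik
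\cite{Ad88} and Nenashev \cite{Ne17}.

\begin{lm}\label{lm:stat}
Let $R$ be a general sum.
\begin{enumerate}
\item Let $(P_x)$ be an irreducible algebraic family of subspaces of $V$.
Suppose that a round does not increase $\dim(P_x\cap R)$ for general $x$.
Then there is a subspace $U_P\subseteq R$, independent of the members, such
that $P_x\cap R=P_x\cap U_P$ for general $x$.
\item Suppose that a round does not increase $\delta(R)$. Then there is a
subspace $U$, independent of the members, such that $F\subseteq U\subseteq
R$ and $gD_\tau\cap R=gD_\tau\cap U$ for all $\tau$ and general $g$. The
images of the members in $V/U$ are independent, and
\[ \dim U\leq\dim F+\sum_{i=1}^l\delta_{\tau(i)}(R). \]
\item If in \textup{(2)} $F=0$ and $V$ is irreducible, then $\delta(R)=0$
or $R=V$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $R^+$ be obtained from $R$ by a round, and let $R'\subseteq R^+$ be
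obtained from $R$ by replacing one member by the new member of its type. In
(1), both $P_x\cap R$ and $P_x\cap R'$ equal $P_x\cap R^+$, by dimension.
So the rational map $(x,g_1,\dots,g_l)\mapsto P_x\cap R$ is independent of
each $g_i$. Its values span a subspace $U_P$ with the required properties.

For (2), apply (1) to the family of translates of each type, and let $U$ be
the sum of $F$ and the resulting spaces. Let $P$ be a member and let $R'$
be obtained by replacing it. Then $R'$ contains $U$ and the other members,
while $P\cap R'=P\cap U$. So the images of the members are independent.
Thus $\dim R/U=\sum_i(\dim D_{\tau(i)}-\delta_{\tau(i)}(R))$, which gives
the inequality.

If $F=0$, then the construction of $U$ is equivariant, so $U$ is a
submodule. This proves (3).
\end{proof}

\begin{cor}\label{cor:window}
Let $V$ be irreducible and $F=0$.
\begin{enumerate}
\item If $R$ has positive loss, then $\codim R\leq(\sum_\tau\dim D_\tau)^2$.
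\item Suppose that there is one type, of dimension $d$. If $R$ has positive
loss, then $\codim R\leq\binom d2$. If $R\neq V$, then the loss is at most
$\binom d2$.
\end{enumerate}
\end{cor}

\begin{proof}
Once $\delta$ is positive, it increases with every round until the sum is
$V$, and it never exceeds $\sum_\tau\dim D_\tau$. This gives (1). In (2),
each new member increases the loss by $\delta$ and the dimension by
$d-\delta$, and $\delta$ takes each of the values $1,\dots,d-1$ at most
once.
\end{proof}

\section{First course: large modules}\label{sec:large}

Subsection \ref{ssec:pencil} proves Theorem \ref{thm:criterion}, and
Subsection \ref{ssec:free} constructs free germs in minimal orbits. In
Subsection \ref{ssec:proofs} we prove Theorem \ref{thm:semisimple} and
reduce Theorem \ref{thm:simple} to the cubic weights.

\subsection{Collisions and pencils}\label{ssec:pencil}

Let $C$ be as in Theorem \ref{thm:criterion}, and let $Y\subseteq\PP C$ be
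a germ of dimension $s$ at $p$. Choose local coordinates
$(x_1,\dots,x_s,y_1,\dots,y_{n-1-s})$ with $Y=\{y=0\}$, and a local lift
$\phi(x,y)\in C$. Then $Y$ is free if and only if the vectors
\[ \partial_x^\alpha\phi\ \ (|\alpha|\leq3),\qquad
   \partial_{y_b}\phi,\qquad \partial_{x_a}\partial_{y_b}\phi, \]
evaluated at the origin, are linearly independent. Assume this, and let
$F_Y$ be the span of those of order at most two. Then
\[ \dim F_Y=(s+1)n-\tbinom{s+1}2. \]
We identify $W:=T_pY$ with the space of $x$-coordinates. The third
derivatives embed $S^3W$ in $V$, with $F_Y\cap S^3W=0$.

The first limit in the next lemma is Galuppi's description of colliding
double points \cite[Proposition 21]{Ga}, with normal directions added.
Collisions were applied to secant varieties in \cite{GO}.

\begin{lm}\label{lm:collision}
Let $w_1,\dots,w_s$ be a basis of $W$, and put $w_0:=0$ and
$W_a:=\la w_1,\dots,w_a\ra$. Each of the spaces
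\[ F_Y\oplus\la(w_a-w_b)^3\mid 0\leq b<a\leq s\ra
   \qquad\text{and}\qquad F_Y\oplus\bigoplus_{a=1}^s w_a^2W_a \]
is a limit of direct sums of $s+1$ tangent spaces to $C$.
\end{lm}

\begin{proof}
Take the tangent spaces at the points $tw_a$ of $Y$, and let $t\to0$. The
limit of their sum contains the tangent space at the origin. Difference
quotients of first derivatives of $\phi$ give the rest of $F_Y$. With
$w=w_a-w_b$, Taylor expansion gives
\[ \phi(tw_a)-\phi(tw_b)-\tfrac t2\bigl(\partial_w\phi(tw_a)
   +\partial_w\phi(tw_b)\bigr)=-\tfrac{t^3}{12}\,\partial_w^3\phi(0)+O(t^4). \]
So the limit contains the first space. The cubes have the same span as the
$w_a^3$ and the $w_a^2w_b-w_aw_b^2$ with $1\leq b<a$. Hence the first space
has dimension $(s+1)n$ and equals the limit. To obtain the second, replace
$w_a$ by $t^{-a}w_a$ and let $t\to0$ again.
\end{proof}

Now let $s=2$. Let $T$ be the tangent space to $C$ over $p$, choose a
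two-dimensional subspace $\Sigma\subseteq S^3W$, and put
\begin{equation}\label{eq:D}
 D_0:=F_Y\oplus\Sigma,\qquad D_1:=F_Y\oplus S^3W.
\end{equation}
Then $T\subseteq D_0\subseteq D_1$, with $\dim D_0=3n-1$ and
$\dim D_1=3n+1$.

\begin{prop}\label{prop:pencil}
Let $k=3i+j$. For $e=0,1$ let $R_e$ be a general sum of $i$ translates of
$D_e$ and $j$ translates of $T$. Then
\[ \dim\overline{kC}\geq\min\{\dim R_0+i,\ \dim R_1\}. \]
\end{prop}

\begin{proof}
Any three distinct points of $\PP W$ are represented by $w_1,w_2,w_1-w_2$
for some basis. Their cubes span a general hyperplane in $S^3W$, because a
general plane meets the twisted cubic in three distinct points. By Lemma
\ref{lm:collision}, $F_Y\oplus\Sigma'$ is therefore a limit of sums of
three tangent spaces for \emph{every} hyperplane $\Sigma'$. This applies to
$D_0+\CC b$ for all $b\in D_1\setminus D_0$.

Use the same group elements for $R_0$ and $R_1$, and let $g_1,\dots,g_i$ be
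those that translate $D_e$. For general $b_1,\dots,b_i\in D_1$ we obtain
\[ \dim\overline{kC}\geq\dim S,\qquad
   S:=R_0+\la g_1b_1,\dots,g_ib_i\ra. \]
If the $g_lb_l$ are independent modulo $R_0$, then $\dim S=\dim R_0+i$.
Otherwise some $g_lb_l$ lies in the span of $R_0$ and the other vectors.
That span does not involve the general vector $b_l$, so it contains
$g_lD_1$. Thus $g_lD_1\subseteq S$. By symmetry this holds for every $l$,
and $S=R_1$.
\end{proof}

The last step is a symmetric case of Rado's theorem on independent
transversals \cite{Ra42}. The vectors $b_l$ play a role similar to that of
the simple points in the differential Horace method of \cite{AH95}.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $k$ be $\lfloor N/n\rfloor$ or $\lceil N/n\rceil$, and write $k=3i+j$
with $0\leq j\leq2$. As $n\geq3$, we have
\[ i\geq 6n^2-1\geq\tfrac12(9n^2+7n)=2n+\tbinom{3n+1}2
   \geq 7n+\tbinom{3n-1}2. \]
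A general sum of $i+2$ translates of $D_0$ has nominal dimension less than
$N+7n-i\leq N-\binom{3n-1}2$. By Corollary \ref{cor:window} it is direct.
Since $T\subseteq D_0$, the sum $R_0$ is direct too, and $\dim R_0+i=kn$.

By the same corollary, a general sum of $i$ translates of $D_1$ is either
$V$ or has dimension at least $i(3n+1)-\binom{3n+1}2\geq kn$. Hence
$\dim R_1\geq\min\{kn,N\}$, and Proposition \ref{prop:pencil} applies.
\end{proof}

\subsection{Free germs in minimal orbits}\label{ssec:free}

From now on $X$ is a minimal orbit. Put $\ft:=T_pX$, and let
$\Phi_d\subseteq S^d\ft^*$ consist of the terms of degree $d$ of the
elements of $V^*$ that vanish to order at least $d$ at $p$. Filtering by
the order of vanishing, we see that a germ with tangent space $W$ is free
as soon as
\begin{equation}\label{eq:graded}
 \Phi_2\to(W\cdot\ft)^*\quad\text{and}\quad\Phi_3\to(S^3W)^*
 \quad\text{are surjective},
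\end{equation}
where $W\cdot\ft\subseteq S^2\ft$. We call $W$ \emph{curved} if
$\Phi_2\to(S^2W)^*$ is surjective. These conditions are open in $W$. The
following observation helps to check them.

\begin{lm}\label{lm:skew}
For $i=1,2$ let $w^i_1,\dots,w^i_s$ be independent vectors in a space
$\ft_i$, and let $t^i_1,\dots,t^i_s\in\ft_i$. If
$\sum_a(w^1_a\otimes t^2_a+t^1_a\otimes w^2_a)=0$, then
$t^i_a=\sum_bc^i_{ab}w^i_b$ for matrices with $c^2=-(c^1)^{\mathsf T}$. If
there are three spaces and the relation holds for each pair, then
$c^1=c^2=c^3$, and this matrix is skew-symmetric.
\end{lm}

\begin{proof}
Reducing modulo the span of the $w^2_b$ shows that each $t^2_a$ lies in
that span, and likewise for $t^1_a$. Now compare coefficients. With three
spaces, any two of the matrices equal minus the transpose of the third.
\end{proof}

If $\lambda=\lambda_1+\dots+\lambda_r$ is a sum of dominant weights, then
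$X$ maps onto the minimal orbit $X_i$ of each $\lambda_i$, and embeds in
their product. Write $\ft\to\ft_i$ for the differentials.

\begin{lm}\label{lm:sum}
Suppose that $W\subseteq\ft$ maps injectively to every $\ft_i$. Then
\eqref{eq:graded} holds if
\textup{(a)} $r=3$, or \textup{(b)} $r=2$ and the image of $W$ in $\ft_1$
is curved.
\end{lm}

\begin{proof}
By the Borel--Weil theorem, $V^*$ contains the products of sections taken
from the $V_{\lambda_i}^*$. Hence $\Phi_2$ contains $\Phi_2(X_1)$ and
$\ft_i^*\ft_j^*$ for $i\neq j$. Likewise $\Phi_3$ contains
$\ft_1^*\ft_2^*\ft_3^*$ in case (a), and $\Phi_2(X_1)\ft_2^*$ in case (b).
This proves the second half of \eqref{eq:graded}.

Let $(w_a)$ be a basis of $W$, and suppose that $\Phi_2$ annihilates
$q=\sum_aw_at_a$. Then Lemma \ref{lm:skew} applies to the images of the
$w_a$ and $t_a$ in each pair of spaces $\ft_i$. In case (b), the image
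$\sum c^1_{ab}w^1_aw^1_b$ of $q$ is annihilated by $\Phi_2(X_1)$, so $c^1$
is skew-symmetric and $c^2=c^1$. In both cases we get one skew-symmetric
matrix $c$. Since $\ft\to\bigoplus_i\ft_i$ is injective,
$t_a=\sum_bc_{ab}w_b$, and $q=0$.
\end{proof}

\begin{lm}\label{lm:grass}
Let $X$ be the Grassmannian of all, or of all isotropic, $h$-dimensional
subspaces of $E$, in its Pl\"ucker embedding. Let
$W\subseteq\ft\subseteq\Hom(p,E/p)$, and let $p_0\subseteq p$ be a subspace
such that $W\otimes p_0\to E/p$ is injective.
\begin{enumerate}
\item If $\dim p_0=2$, then $W$ is curved. If $\dim p_0=3$, then every germ
tangent to $W$ is free.
\item If $\dim p_0\leq3$ and $m-h\geq9$, then such a plane $W$ exists.
\end{enumerate}
The spinor variety of $\SO_{2r}$, $r\geq9$, has a plane $W$ satisfying
\eqref{eq:graded}.
\end{lm}

\begin{proof}
The ordinary Grassmannian and the spinor variety are parameterised near $p$
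by $t\mapsto\exp t$ in an exterior algebra $\Lambda$. Here $t$ runs through
$\ft=p^*\otimes E/p\subseteq\Lambda^2(p^*\oplus E/p)$ or through
$\ft=\Lambda^2\CC^r$. So $\Phi_d$ is the image of the dual of the
multiplication map $S^d\ft\to\Lambda^{2d}$.

Consider independent vectors $e_i,f_{a,i}\in\Lambda^1$, for $i=1,2,3$ and
$a=1,\dots,s$. Let $W$ have the basis $w_a=\sum_iw^i_a$, where
$w^i_a=e_i\wedge f_{a,i}$. We claim that multiplication is injective on
$S^3W$ and on $W\cdot\Lambda^2$. The first holds because $w_aw_bw_c$ is,
up to sign, $e_1e_2e_3$ times the symmetrisation of
$f_{a,1}f_{b,2}f_{c,3}$ in $a,b,c$.

For the second, split $\Lambda^1$ into three blocks
$\la e_i,f_{1,i},\dots,f_{s,i}\ra$ and a complementary block numbered $0$.
Suppose that $\sum_aw_at_a=0$ with $t_a\in\Lambda^2$. Multiplication by
$w_a$ preserves the parity of the degree in each block, so we may treat
each parity class separately.

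If the $t_a$ have degree one in each of two blocks, choose $i\in\{1,2,3\}$
different from both. The component of degree two in block $i$ reads
$\sum_aw^i_a\otimes t_a=0$, so all $t_a$ vanish. In the remaining class
$t_a=\sum_{i=0}^3t^i_a$, with $t^i_a$ of degree two in block $i$. The
components involving two blocks give $t^0_a=0$ and the relations of Lemma
\ref{lm:skew}. Hence $t_a=\sum_bc_{ab}w_b$ with $c$ skew-symmetric, and
$\sum_aw_at_a$ vanishes already in $S^2(\Lambda^2)$. This proves the claim,
and with it the statement on spinors. If $i$ takes only the values $1,2$,
then the products $w_aw_b$, $a\leq b$, are still independent.

In the ordinary Grassmannian, a subspace $W$ as in the lemma degenerates to
one of this form: scale the restrictions to a complement of $p_0$ to zero.
By openness and invariance, (1) holds there. Curvedness and freeness pass
to any smooth subvariety containing the germ, so (1) holds in the isotropic
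case too.

Statement (2) is clear for the ordinary Grassmannian. In the isotropic
case, $\ft$ consists of the maps $t$ with $(tu,u')+(u,tu')=0$ for all
$u,u'\in p$. Every linear map $p_0\to p_0^\perp/p$ extends to such a $t$,
and $\dim p_0^\perp/p\geq m-h-3\geq6$.
\end{proof}

\begin{prop}\label{prop:exists}
Let $G$ be simple of rank at least two. With finitely many exceptions, $X$
contains a free surface germ unless $\lambda$ is linear or quadratic, and
it has a curved plane if $\lambda$ is quadratic.
\end{prop}

\begin{proof}
All minimal orbits of $G$ have dimension at least two. If $\lambda$ is a
sum of three or more fundamental weights, apply Lemma \ref{lm:sum}(a) to a
general plane. Each group has only finitely many other weights, so we may
assume that $G$ is classical of large rank.

The minimal orbit of a non-linear fundamental weight is then a spinor
variety, or an ordinary or isotropic Grassmannian with $2\leq h\leq m/2$.
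(The spinor variety of $\SO_{2r-1}$ is that of $\SO_{2r}$.) By Lemma
\ref{lm:grass} it has a curved plane, and a free surface germ unless $h=2$.
Lemma \ref{lm:sum}(b) covers the sum of such a weight and any other
fundamental weight. Finally, for a sum of two linear weights a general
plane is curved, as $\Phi_2\supseteq\ft_1^*\ft_2^*$.
\end{proof}

\subsection{Reduction to the cubic weights}\label{ssec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:simple}, assuming Theorem
\ref{thm:cubic} below]
Rational normal curves, projective spaces and quadrics are not defective.
This settles $\SL_2$ and the linear weights. For a fixed group, $n$ is
bounded and only finitely many weights have $N<18n^3$. By Proposition
\ref{prop:exists} and Theorem \ref{thm:criterion}, we may therefore assume
that $G$ is classical and $m$ is large.

Suppose that $\lambda$ has size $b\geq4$. It suffices to show that
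$N\geq18n^3$. We use two consequences of Weyl's dimension formula: $N$ does
not decrease when a dominant weight is added to $\lambda$, and for bounded
$b$ it has order $m^b$. If $b\leq6$ we are done, since $n\leq bm+1$.

If $b\geq7$, then $n\leq m^2$, and we claim that $N$ has order at least
$m^7$. Write $\lambda$ as a sum of fundamental weights. Either a partial
sum has size between $7$ and $12$, or some summand has size $h\geq7$. In
the latter case that summand has dimension $\binom mh$ or
$\binom mh-\binom m{h-2}\geq\frac4{m+4}\binom mh$ with $h\leq m/2$, or is a
spin weight. The claim follows, treating $h=7$ by the case of bounded size.

Cubic weights are covered by Theorem \ref{thm:cubic}. For quadratic weights
$V$ is a space of $m\times m$ matrices whose general element has rank at
least $m-1$. Either the elements of $C$ have rank one and $N/n\sim m/2$, or
they have rank two and $N/n\sim m/4$. In both cases
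$\overline{kC}\neq V$ for $k=\lceil N/n\rceil$, so $C$ is defective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semisimple}]
By Theorem \ref{thm:criterion}, $X$ contains no free surface germ. Neither
does any factor of $X$. Indeed, the finite scheme attached to
$Y\times\{p'\}$ lies in the product of the scheme attached to $Y$ and the
double point at $p'$, so that $Y\times\{p'\}$ is free if $Y$ is.

By Lemma \ref{lm:sum}(a), $\lambda$ is not a sum of three weights whose
minimal orbits have dimension at least two. So $G$ has at most two simple
factors of rank greater than one, and at most five of rank one. Suppose
that $\lambda=d\omega+\lambda'$ with $d\geq3$ on a factor $\SL_2$. Then
$\lambda'\neq0$, as $C$ is defective. Also $\lambda'$ is not a sum of three
non-zero dominant weights, since we could add a positive multiple of
$\omega$ to each. This is the case described in the theorem.

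Otherwise the factors of rank one contribute a factor at most $3^5$ to $N$.
By Proposition \ref{prop:exists}, each other factor has a module of
dimension $O(n)$, or else has a curved plane and a module of dimension
$O(n^2)$. In the second case, Lemma \ref{lm:sum}(b) shows that it is the
only factor of rank greater than one. Thus $N=O(n^2)$. With $N\geq18n^3$
this bounds $N$, which leaves finitely many pairs.
\end{proof}

\section{Second course: the cubic series}\label{sec:cubic}

\begin{thm}\label{thm:cubic}
If $G$ is classical, $\lambda$ is cubic and $m$ is sufficiently large, then
$C$ is not defective.
\end{thm}

We shall again use Proposition \ref{prop:pencil}. The number of available
triples has order $m^2$, and so does the uncertainty in Corollary
\ref{cor:window}. We must reduce the latter to $o(m^2)$. To this end we let
a bounded number of large groups of tangent spaces collide. By Lemma
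\ref{lm:collision}, each group gives a fixed part $F_Y$ and many small
movable pieces $w_a^2W_a$. Subsection \ref{ssec:expand} proves an estimate
for subspaces of $V$, Subsection \ref{ssec:fixed} deals with the fixed
parts, and Subsection \ref{ssec:move} with the movable ones.

Throughout, $m\to\infty$ along one series, and all statements are for large
$m$. Implied constants may depend on the constants in the hypotheses, and
on the parameters $\epsilon$ and $M$ introduced below.

\subsection{The modules}

Let $e_1,\dots,e_m$ be the standard basis of $E$. For $\SO_m$ and $\Sp_m$,
the form pairs $e_i$ with $e_{m+1-i}$. Up to duality the cubic weights are
as follows; the last two occur only for $\SL_m$, and we call them
\emph{mixed}.
\[
\begin{array}{c|c|c|c|c}
\lambda&(u_1,u_2,u_3)&\pi&\nu&\gamma\\ \hline
3\omega_1&(e_1,e_1,e_1)&\sum_{\sigma\in S_3}\sigma&1&1/6\\
\omega_1+\omega_2&(e_1,e_1,e_2)&(1-(13))(1+(12))&2&1/3\\
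\omega_3&(e_1,e_2,e_3)&\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\sigma&3&1/6\\
2\omega_1+\omega_{m-1}&(e_1,e_1,e_m^*)&1+(12)&2&1/2\\
\omega_2+\omega_{m-1}&(e_1,e_2,e_m^*)&1-(12)&3&1/2
\end{array}
\]
Put $\cE:=E\otimes E\otimes E$, or $E\otimes E\otimes E^*$ in the mixed
cases. By Weyl's construction \cite{GW98}, $V$ consists of the traceless
tensors in $\pi\cE$, and $v:=\pi(u_1\otimes u_2\otimes u_3)$ is a highest
weight vector. The number $\nu$ counts the distinct vectors among the
$u_b$, and
\[ n=\nu m+O(1),\qquad N=\gamma m^3+O(m^2),\qquad
   \kappa:=N/n\sim\gamma m^2/\nu. \]

For $s\leq m/10$ we define a germ $Y_s$ at $[v]$. In the formula for $v$,
replace each of the $\nu$ vectors $u$ by $u+\sum_{a=1}^sx_au^{(a)}$. Here
the $u^{(a)}$ are basis vectors of the same space as $u$, all $\nu(s+1)$
indices are distinct, and for $\SO_m$ and $\Sp_m$ they are at most $m/2$.
This germ is free. Use Lemma \ref{lm:sum}(a) in the first and fourth rows,
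Lemma \ref{lm:grass} in the third, and Lemmas \ref{lm:sum}(b) and
\ref{lm:grass} in the other two.

Define $T,D_0,D_1$ by \eqref{eq:D} for the germ $Y_2$. Let $D$ be either
$D_0$ or $D_1$, and put $d:=\dim D=3n\mp1$. We write $R(F;i,j)$ for a
general sum of $F$, $i$ translates of $D$ and $j$ translates of $T$. A
round adds $n+d\leq4n+1$ to the nominal dimension, and $\delta\leq n+d$.

\subsection{An improvement of the averaging inequality}\label{ssec:expand}

Let $U\subseteq V$ be a subspace, and let $\rho$ be the dimension of the
image in $V/U$ of a general translate of $T$. Lemma \ref{lm:average} says
that $\dim V/U\leq(\rho/n)N$. For the cubic series more is true.

\begin{lm}\label{lm:expand}
We have $\dim V/U\leq7^\rho$ and $\dim V/U\leq(\rho/n)^2N+O(m^2)$.
\end{lm}

\begin{proof}
The condition that $\dim(gT\cap U)\geq n-\rho$ for all $g$ is closed and
$G$-invariant in $U$. By Borel's fixed point theorem we may assume that $U$
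is stable under the negative Borel subgroup, and that the image of
$T=\fg v$ in $V/U$ has dimension at most $\rho$.

Then $U$ is a sum of weight spaces, so at most $\rho$ negative root vectors
$\xi$ satisfy $\xi v\notin U$. Order the negative root vectors with these
on the left. By the Poincar\'e--Birkhoff--Witt theorem, $V/U$ is spanned by
the ordered monomials in these root vectors alone, applied to $v$. Each
root vector satisfies $\xi^3=0$ on $E$, hence $\xi^7=0$ on $\cE$. This
proves the first bound.

For the second, put $B:=\la e_1,e_2,e_3,e_{m-2},e_{m-1},e_m\ra$, and let
$A$ be spanned by the other basis vectors. For each of the $\nu$ vectors
$u$, let $A_u$ be $A$ or $A^*$, according as $u\in E$ or $u\in E^*$. For
$a\in A_u$, let $\xi_u(a)\in\fg$ be the combination of negative root
vectors that sends $u$ to $a$, kills the other basis vectors of $B$ or
$B^*$, and maps $A_u$ into $B$ or $B^*$. Put
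\[ K_u:=\{a\in A_u\mid\xi_u(a)v\in U\},\qquad \rho_u:=(\codim K_u)/m. \]
Distinct basis vectors $a$ and distinct $u$ give distinct roots, so
$\sum_u\rho_u\leq\rho/m$.

Let $a_b\in A_{u_b}$ for $b=1,2,3$, and apply the three operators
$\xi_{u_b}(a_b)$ to $v$ in any order. The component of the result in
$\cE_0:=A_{u_1}\otimes A_{u_2}\otimes A_{u_3}$ arises only when each
operator replaces a different tensor factor. Since $\pi$ absorbs the
permutations fixing $(u_1,u_2,u_3)$, this component is a fixed non-zero
multiple of $\pi(a_1\otimes a_2\otimes a_3)$. If some $a_b$ lies in
$K_{u_b}$, apply that operator first; the result then lies in $U$. Hence
$\dim U\geq\dim\pi(L)$, where
\[ L:=K_{u_1}\otimes A_{u_2}\otimes A_{u_3}
   +A_{u_1}\otimes K_{u_2}\otimes A_{u_3}
   +A_{u_1}\otimes A_{u_2}\otimes K_{u_3}. \]

Give $\cE_0$ its standard Hermitian form. Let $\Pi$ be the orthogonal
projection onto $(\ker\pi)^\perp$, and $\Pi_b$ that onto $K_{u_b}^\perp$.
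Then
\[ \rk(\pi|_{\cE_0})-\dim\pi(L)=\dim\bigl((\ker\pi)^\perp\cap L^\perp\bigr)
   \leq\tr\bigl(\Pi\,(\Pi_1\otimes\Pi_2\otimes\Pi_3)\bigr). \]
The operator $\Pi$ is given by an element of the group algebra of $S_3$ or
$S_2$ that does not depend on $m$. Each permutation other than the identity
contributes $O(m^2)$ to the trace. As
$\tr\Pi=\rk(\pi|_{\cE_0})=N+O(m^2)$, the coefficient of the identity is
$\gamma$. We conclude that
\[ \dim V/U\leq\rho_{u_1}\rho_{u_2}\rho_{u_3}N+O(m^2). \]
All $\rho_u$ lie in $[0,1]$. For each of $\nu=1,2,3$ the product is
therefore at most the square of the mean of the $\nu$ numbers $\rho_u$, and
this mean is at most $\rho/(\nu m)=\rho/n+O(1/m)$.
\end{proof}

We use this estimate only through the following consequence.

\begin{lm}\label{lm:small}
Suppose that $i,j\geq\kappa/6$ and $id+jn\geq N-O(m^2)$. If $F$ is any
subspace with $R(F;i,j)\neq V$, then
\[ \dim F=O(m^2)\qquad\text{and}\qquad
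   \delta\bigl(R(F;i-5n,j-5n)\bigr)=O(1). \]
\end{lm}

\begin{proof}
One of the $5n$ rounds leading from $R(F;i-5n,j-5n)$ to $R(F;i,j)$ does not
increase $\delta$. Let it start at $R(F;i',j')$, and let $U\supseteq F$ be
given by Lemma \ref{lm:stat}(2). Then $U\neq V$. Write $\dim V/U=\theta N$,
and define $\rho$ as above. Since the translates of $T$ span $V$, we have
$\rho\geq1$.

The members are independent in $V/U$. By Lemma \ref{lm:average}, each
translate of $D$ contributes at least $\theta d$ there. Hence
\[ j'\rho\leq\theta(N-i'd)\leq\theta\bigl(j'n+O(m^2)\bigr). \]
Since $j'n$ has order $m^3$, this and Lemma \ref{lm:expand} give
\[ \rho/n\leq\theta+O(1/m)\leq(\rho/n)^2+O(1/m). \]
Thus the smaller of $\rho$ and $n-\rho$ is $O(1)$. But
$j'\leq\dim V/U\leq7^\rho$, so it is $n-\rho$ that is bounded. Then
$\theta=1-O(1/m)$, that is, $\dim U=O(m^2)$. By Lemma \ref{lm:average} we
get $\delta(R(F;i',j'))=O(1)$, and both assertions follow.
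\end{proof}

\subsection{The fixed parts}\label{ssec:fixed}

Fix $0<\epsilon\leq1/200$ and a positive integer $M$, and put
$s:=\lfloor\epsilon m\rfloor$.

\begin{lm}\label{lm:fixed}
There are translates $Y^1,\dots,Y^M$ of $Y_s$ and a constant $c$ such that
$F:=\sum_\mu F_{Y^\mu}$ has the following properties.
\begin{enumerate}
\item $\dim F=M\dim F_{Y_s}-O(m)$.
\item If $id+jn\leq N-cm^2$, then $R(F;i,j)$ has no loss.
\end{enumerate}
\end{lm}

\begin{proof}
Write $E=A\oplus B_1\oplus\dots\oplus B_M$, where each $B_\mu$ is a
translate of the six-dimensional space $B$ above, and all summands are
spanned by basis vectors. For $\SO_m$ and $\Sp_m$ the decomposition is
orthogonal. Choose $Y^\mu$ such that its base point $v_\mu$ has all three
tensor factors in $B_\mu$ or $B_\mu^*$. Let $H\subseteq G$ be the classical
group of $A$. As an $H$-module,
\[ \cE=\cE_0\oplus\bigoplus_\beta\cE_\beta\oplus\cE_{\geq2}. \]
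Here $\beta$ runs through the basis vectors of the $B_\mu$, and in the
mixed cases also of the $B_\mu^*$. The tensors in $\cE_0$ have all factors
in $A$ or $A^*$, those in $\cE_\beta$ have two such factors and one factor
$\beta$, and those in $\cE_{\geq2}$ have at most one such factor. Note that
$\dim\cE_{\geq2}=O(m)$.

The space $F_{Y^\mu}$ lies in the span of $\fg\fg v_\mu$, and two elements
of $\fg$ alter at most two tensor factors. So $F_{Y^\mu}$ lies in the sum
of $\cE_{\geq2}$ and the $\cE_\beta$ with $\beta$ in $B_\mu$ or $B_\mu^*$.
This proves (1). It also shows that $F$ projects to zero in $\cE_0$, and to
a subspace of dimension at most $(s+1)n\leq(3\epsilon+o(1))m^2$ in each
$\cE_\beta$.

For (2) it suffices to find one choice of members that are independent
modulo $F$. Translate $Y_2$ into $\cE_0$, and take general $H$-translates
of the resulting spaces $T$ and $D$. The germ then lies in the minimal
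orbit of an irreducible $H$-module $V_A\subseteq\cE_0$ of the same series,
with $\dim V_A=N-O(m^2)$.

At a point $q$ of this germ, the tangent space $\fg q$ is the direct sum of
a subspace of $V_A$ and subspaces of the $\cE_\beta$. The part in
$\cE_\beta$ comes from the elements of $\fg$ that map $A$ or $A^*$ into
$\CC\beta$. It is obtained by contracting $q$ with linear forms, so it
consists of traceless tensors. Its dimension $t_\beta$ is at most $\nu$,
and at most $\nu-1$ in the mixed cases. The table gives
\begin{equation}\label{eq:third}
 t_\beta\leq3,\qquad \kappa\,t_\beta\leq(\tfrac13+o(1))m^2.
\end{equation}
The space $F_{Y_2}$ is spanned by the values and first derivatives of
sections of the bundle of tangent spaces along the surface, and
$S^3W\subseteq V_A$. Hence $D$ splits in the same way, and its part in
$\cE_\beta$ has dimension at most $3t_\beta$.

If $c$ is large enough, then the parts in $V_A$ of all members are
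independent, by Corollary \ref{cor:window}(1) for $H$. Decompose each
$\cE_\beta$ into irreducible $H$-modules. The traceless tensors fill the
non-trivial summands $Q$. Each of these is the traceless part of a
symmetric square, an exterior square or $A\otimes A^*$, so
$\dim Q\geq(\frac12-o(1))m^2$. It remains to show, for each $Q$, that the
projections of the members to $Q$ are independent modulo the projection
$F_Q$ of $F$.

Suppose not. The two types in $Q$ have dimensions at most $3$ and $9$.
After a bounded number of further rounds, Lemma \ref{lm:stat}(2) therefore
applies with $\delta>0$, and yields a subspace $U\subseteq Q$. By Lemma
\ref{lm:average}, $\delta>0$ implies $\dim U\geq\frac19\dim Q$. Moreover
$3i+j\leq(1+o(1))\kappa$. So Lemmas \ref{lm:stat}(2) and \ref{lm:average},
with \eqref{eq:third}, give
\[ \dim U\leq\dim F_Q+(1+o(1))\,\kappa\,t_\beta\,\frac{\dim U}{\dim Q}
   \leq\dim F_Q+(\tfrac23+o(1))\dim U. \]
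Hence $\dim F_Q\geq(\frac1{54}-o(1))m^2$. This is impossible, as
$3\epsilon<\frac1{54}$.
\end{proof}

\subsection{The movable parts}\label{ssec:move}

We can now gain the required order of magnitude over Corollary
\ref{cor:window}.

\begin{prop}\label{prop:approx}
If $i,j\geq\kappa/5$ and $id+jn=N+O(m)$, then $\codim R(0;i,j)=o(m^2)$.
\end{prop}

\begin{proof}
Fix $\epsilon$ as above and $M\geq500/\epsilon^2$, and take $F$ from Lemma
\ref{lm:fixed}. Put
\[ f:=M\tbinom{s+1}2\geq(250-o(1))m^2,\qquad j_0:=j-M(s+1). \]
In the tangent space of each $Y^\mu$ fix a complete flag
$W_{\mu,1}\subset\dots\subset W_{\mu,s}$. Let $M$ groups of $s+1$ tangent
spaces collide as in Lemma \ref{lm:collision}. This shows that
$\dim R(0;i,j)$ is at least the dimension of
\begin{equation}\label{eq:total}
 R(F;i,j_0)+\sum_{\mu=1}^M\sum_{a=1}^sw_{\mu,a}^2W_{\mu,a},
\end{equation}
where the vectors $w_{\mu,a}\in W_{\mu,a}$ are general and independent of
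one another. The dimensions of the $Ms$ pieces on the right add up to $f$.

First consider $R(F;i,j_0)$. By Lemma \ref{lm:fixed}(1), its nominal
dimension is $N-f+O(m)$. Adding $5n$ rounds increases this by at most
$(180+o(1))m^2$, so the result is not $V$. Lemma \ref{lm:small} gives
$\delta(R(F;i,j_0))=O(1)$. On the other hand, after removing $O(m)$ rounds
there is no loss, by Lemma \ref{lm:fixed}(2). Each member that we put back
loses $O(1)$. Therefore
\[ \dim R(F;i,j_0)=N-f+O(m). \]

Now add the pieces one at a time. Let $R$ be the sum obtained so far; the
pieces already added are regarded as part of its fixed subspace. If at some
stage $\codim R\leq s(4n+1)$, then \eqref{eq:total} has codimension at most
$13\epsilon m^2$. Suppose that this never happens, and let
$P_w=w^2W_{\mu,a}$ be the next piece. It has dimension $a\leq s$. After at
most $s$ rounds we reach a sum $R'\supseteq R$ such that one more round
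does not increase $\dim(P_w\cap R')$ for general $w$. By our assumption,
$R'\neq V$.

Lemma \ref{lm:stat}(1) gives a subspace $U_P\subseteq R'$, independent of
the members, with $P_w\cap R'=P_w\cap U_P$. Thus $U_P$ together with at
least $i$ general translates of $D$ and $j_0$ general translates of $T$
does not span $V$. By Lemma \ref{lm:small}, $\dim U_P=O(m^2)$. The spaces
$P_w$ are translates of one another in the irreducible
$\GL(W_{\mu,a})$-module $S^3W_{\mu,a}$. So Lemma \ref{lm:average} gives
\[ \dim(P_w\cap R)\leq\min\Bigl\{a,\ \frac{a\dim U_P}{\binom{a+2}3}\Bigr\}
   =O(m^{2/3}). \]
There are $O(m)$ pieces, so \eqref{eq:total} has codimension $O(m^{5/3})$.

In either case $\codim R(0;i,j)\leq13\epsilon m^2$ for large $m$. As
$\epsilon$ can be arbitrarily small, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $k$ be $\lfloor\kappa\rfloor$ or $\lceil\kappa\rceil$, and put
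$i:=\lfloor k/4\rfloor$ and $j:=k-3i$. By Proposition \ref{prop:pencil} it
suffices to show that $R(0;i,j)$ has no loss for $D=D_0$, and equals $V$
for $D=D_1$. Write
\[ R^t:=R(0;i+t,j+t),\qquad \delta_t:=\delta(R^t)\qquad(t\in\mathbb Z). \]
By Lemma \ref{lm:stat}(3), $\delta_{t+1}>\delta_t$ whenever $\delta_t>0$
and $R^t\neq V$.

Let $D=D_0$. Then $R^0$ has nominal dimension $kn-i$. Let $l$ be maximal
such that $R^l$ has nominal dimension at most $N$. Then $l\sim\kappa/(16n)$
has order $m$. If $R^0$ has positive loss, then none of $R^0,\dots,R^l$ is
$V$, and so $\delta_t\geq t+1$ for $0\leq t\leq l$. The round starting at
$R^t$ increases the loss by at least $\delta_t$. Hence
$\codim R^l\geq l^2/2$, contradicting Proposition \ref{prop:approx}.

Let $D=D_1$. Then $R^0$ has nominal dimension $kn+i$. Let $l$ be maximal
such that $R^{-l}$ has nominal dimension at least $N$. Again
$l\sim\kappa/(16n)$, and in particular $l<n$. Suppose that $R^0\neq V$. For
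$1\leq t\leq l$, either $\delta_{-t}=0$ or $\delta_{-t}\leq\delta_0-t$; in
both cases $\delta_{-t}\leq n+d-t$. So a general translate of $T$ or of $D$
adds at least $t/2$ to the dimension of $R^{-t}$. Hence
$\codim R^{-l}\geq l^2/4$, again contradicting Proposition
\ref{prop:approx}.
\end{proof}

This completes the proof of Theorem \ref{thm:simple}.

\section{Conclusion and further research}

Up to a finite list, the defects found in \cite{BD04} for adjoint modules,
and the similar ones of the other matrix spaces, are the only defects of
minimal orbits of simple groups. In all other modules the generic rank is
given by counting parameters.

Two problems remain on the level of dimensions. The first is to determine
the finite list. Theorem \ref{thm:criterion} gives explicit bounds wherever
it applies, but we have not tracked the constants in Section
\ref{sec:cubic}. In particular, the exact list of defective Grassmannians
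conjectured in \cite{BDG07} is not established here.

The second concerns semisimple groups. Theorem \ref{thm:semisimple} does
not treat $N<18n^3$, and it does not decide which of its exceptional
products with $\PP^1$ are defective. The argument of Section
\ref{sec:cubic} suggests that for minimal orbits a hypothesis of the form
$N\geq cn^2$ might suffice. The quadratic series show that the exponent
cannot be lowered further.

\end{document}
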